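\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Uniformization of bounded domains and compact manifolds with K\"ahler Kobayashi metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32F45, 32Q20, 32Q30, 53C55}
\keywords{Kobayashi metric, K\"ahler--Einstein metric, Holomorphic sectional curvature, Ball quotients}

\begin{abstract}
We prove that the Kobayashi metric of a bounded domain in $\CC^n$ is a complete K\"ahler metric if and only if the domain is covered by the unit ball. Nothing is assumed about the boundary, and the same characterization holds for compact complex manifolds. In particular, we determine all bounded pseudoconvex domains on which the Kobayashi and K\"ahler--Einstein metrics are proportional.
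\end{abstract}

\maketitle

\section{Introduction}
The Kobayashi metric is a basic biholomorphic invariant of a complex manifold, and in general it is only a Finsler metric. On the unit ball $\BB^n$, and hence on every manifold covered by $\BB^n$, it is a complete K\"ahler metric. Such manifolds include compact ones, and also the strongly pseudoconvex domains with nontrivial fundamental group of Burns and Shnider \cite{BS}. The problem considered here is whether there are other examples.

Its study goes back to Wong \cite{Wong}. The principal known results, due to Stanton \cite{St} and to Gaussier and Zimmer \cite{GZ} respectively, are the following.

\begin{thm}\label{known}
(1) Let $X$ be a complete hyperbolic manifold whose Kobayashi metric is Hermitian. If the Kobayashi and Carath\'eodory metrics agree at some point, then $X$ is biholomorphic to $\BB^n$.

(2) Let $\Omega\subset\CC^n$ be a bounded strongly pseudoconvex domain with $C^2$ boundary. If its Kobayashi metric is K\"ahler, then $\Omega$ is covered by $\BB^n$.
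\end{thm}

By Lempert's theorem \cite{L1,L2}, statement (1) covers bounded convex domains. Gaussier and Zimmer asked for which bounded pseudoconvex domains two of the Kobayashi, Bergman and K\"ahler--Einstein metrics are proportional. Later Liu, Pu and Wang \cite{LPW} studied asymptotic coincidences of invariants on pseudoconvex domains of finite type in $\CC^2$, and Wang \cite{Wang} applied their theorem to K\"ahler Kobayashi metrics on these domains. Ge and Zhou \cite{GeZ} recently gave Finsler versions of Theorem \ref{known}. In both parts of Theorem \ref{known}, the curvature is bounded from above by means of bounded holomorphic functions which realize the Kobayashi metric. Such functions are not available on a general domain or on a compact manifold.

Our main theorem solves the problem for all bounded domains.

\begin{thm}\label{main}
For a bounded domain $\Omega\subset\CC^n$, the following are equivalent.

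(1) $\Omega$ is covered by $\BB^n$.

(2) The Kobayashi metric $K_\Omega$ is a complete K\"ahler metric.

(3) $\Omega$ is pseudoconvex, and $K_\Omega$ is a constant multiple of its complete K\"ahler--Einstein metric.

(4) $\Omega$ is pseudoconvex, and some holomorphic map $\varphi:\BB^n\to\Omega$ satisfies $K_\Omega(\varphi(0),d\varphi_0(v))=|v|$ for all $v\in\CC^n$.

If $\Omega$ is taut and $\partial\Omega$ is $C^2$ and strongly pseudoconvex near a point $p$, they are also equivalent to

(5) $K_\Omega$ is Hermitian on $\Omega\cap V$ for some neighbourhood $V$ of $p$.
\end{thm}

Completeness cannot be omitted in (2), as the punctured ball shows for $n\geq2$. For compact manifolds we obtain the following. We make no claim about other noncompact manifolds.

\begin{thm}\label{cpt}
For a compact connected complex manifold $X$ of dimension $n$, the following are equivalent.

(1) $X$ is covered by $\BB^n$.

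(2) The Kobayashi metric $K_X$ is K\"ahler.

(3) $K_X$ is Hermitian, and $X$ admits some K\"ahler metric.
\end{thm}

By Lu's theorem \cite{Lu}, a bounded domain with a complete Bergman metric of constant holomorphic sectional curvature is biholomorphic to $\BB^n$. So Theorem \ref{main} has the following consequence.

\begin{cor}
Let $\Omega\subset\CC^n$ be a bounded domain with complete Bergman metric. Its Bergman and Kobayashi metrics are proportional if and only if $\Omega$ is biholomorphic to $\BB^n$.
\end{cor}

A bounded pseudoconvex domain with $C^2$ boundary is taut \cite{KR} and has a strongly pseudoconvex boundary point. For these domains neither completeness nor the K\"ahler condition has to be assumed.

\begin{cor}
The Kobayashi metric of a bounded pseudoconvex domain with $C^2$ boundary is Hermitian if and only if the domain is covered by $\BB^n$.
\end{cor}

Our argument has a parallel in \cite{LPW}. There, invariants are carried to the limit of a sequence of domains with controlled geometry, where a quotient of volume elements is forced to equal one, or the curvature to be constant, so that the limit is covered by the ball. We consider the quotient of the K\"ahler--Einstein volume element by that of the Kobayashi metric, and we use a scaling sequence, as in \cite{LPW}, to treat (5).

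The lower bound for this quotient rests on the extremal discs and boundary-unitary frames introduced in \cite{OAI} to prove Kobayashi's ampleness conjecture. On compact manifolds the bound is a case of the volume Schwarz lemma which Zhang \cite{Zh} extracted from that proof, and we extend it to all bounded pseudoconvex domains. The upper bound would follow from Yau's Schwarz lemma \cite{Y1} if the Ricci curvature of the Kobayashi metric were known to be bounded below. We replace that hypothesis by the finiteness of the Euclidean volume.

Section \ref{sec2} collects the preliminaries. In Section \ref{sec3} we prove the lower bound and study the scaling sequence. Theorems \ref{main} and \ref{cpt} are proved in Section \ref{sec4}.

\section{Preliminaries}\label{sec2}
\subsection{Notations}
(1) $\Delta$ is the unit disc, $d\lambda$ is Lebesgue measure, and $\langle\psi\rangle$ is the mean value of $\psi$ on $\partial\Delta$.

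(2) Manifolds are connected, $TX$ is the holomorphic tangent bundle, and Hermitian metrics are positive definite and $C^\infty$. For such a metric $g$ we write $|v|_g^2=g_{i\bar j}v^i\bar v^j$, $dV_g=\det g\,d\lambda$ and $\square_g=g^{i\bar j}\partial_i\partial_{\bar j}$.

(3) $g_\BB$ is the metric on $\BB^n$ with potential $-\log(1-|z|^2)$. Its determinant is $(1-|z|^2)^{-n-1}$.

\subsection{The Kobayashi Metric}
For a complex manifold $X$ and $v\in T_zX$, let
\[
K_X(z,v):=\inf\{a>0:\ f(0)=z,\ af'(0)=v\text{ for some }f\in\operatorname{Hol}(\Delta,X)\}.
\]
We call $K_X$ \emph{Hermitian} (resp. \emph{K\"ahler}) on an open set if $K_X(z,v)=|v|_g$ there for a Hermitian (resp. K\"ahler) metric $g$.

\begin{rmk}\label{basic}
We use the following standard facts, see \cite{Ko}. One has $K_{\BB^n}=|\cdot|_{g_\BB}$, and holomorphic coverings preserve the Kobayashi metric. If $K_X$ is a complete Hermitian metric, then $X$ is taut. Taut domains are pseudoconvex. If $X$ is taut and $K_X(z,v)=1$, there is an \emph{extremal disc}, that is, $f\in\operatorname{Hol}(\Delta,X)$ with $f(0)=z$ and $f'(0)=v$.
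\end{rmk}

\subsection{Holomorphic Sectional Curvature}
The Chern connection $\nabla$ of $g$ has coefficients $\Gamma_{ik}^p=g^{p\bar q}\partial_ig_{k\bar q}$ and curvature $R_{i\bar jk\bar l}=-g_{p\bar l}\partial_{\bar j}\Gamma^p_{ik}$. We put
\begin{gather*}
H(g)(v):=\frac{2R(v,\bar v,v,\bar v)}{|v|_g^4},\qquad \Ric(g)_{i\bar j}:=-\partial_i\partial_{\bar j}\log\det g,\\
S:=g^{i\bar j}g^{k\bar l}R_{i\bar jk\bar l}=\tr_g\Ric(g),\qquad \widehat S:=g^{i\bar l}g^{k\bar j}R_{i\bar jk\bar l}.
\end{gather*}
Then $H(g_\BB)=-4$ and $\Ric(g_\BB)=-(n+1)g_\BB$. If $g$ is K\"ahler, then $S=\widehat S$. A complete K\"ahler manifold with $H\equiv-4$ is covered by $\BB^n$ \cite[Chapter IX]{KN}.

For a holomorphic curve $f$ with $f'\neq0$, the Gauss equation reads
\begin{equation}\label{gauss}
\partial_\zeta\partial_{\bar\zeta}\log|f'|_g^2=-\tfrac12H(g)(f')\,|f'|_g^2+\frac{|(\nabla_\zeta f')^\perp|_g^2}{|f'|_g^2},
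\end{equation}
where $\perp$ denotes the component orthogonal to $f'$. The first assertion below is due to Wong \cite{Wong}, and the second is Berger's averaging argument.

\begin{lemma}\label{lower}
Let $X$ be taut and $K_X=|\cdot|_g$ on an open set. On this set $H(g)\geq-4$ and
\[
\Theta:=\tfrac12(S+\widehat S)+n(n+1)\geq0.
\]
Moreover, $\Theta(z)=0$ if and only if $H(g)\equiv-4$ at $z$.
\end{lemma}

\begin{proof}
Let $f$ be an extremal disc for a unit vector $v$. The function $(1-|\zeta|^2)^2|f'|_g^2$ has a local maximum at $0$, so the left side of \eqref{gauss} is at most $2$ there. Hence $H(g)(v)\geq-4$. The rest follows because the mean of $R(v,\bar v,v,\bar v)$ over the unit sphere is $(S+\widehat S)/(n(n+1))$.
\end{proof}

Let $\eta_i:=\Gamma^k_{ik}-\Gamma^k_{ki}$ be the torsion $(1,0)$-form, which vanishes if $g$ is K\"ahler. For a $(1,0)$-form $\alpha$ put $\operatorname{div}\alpha:=g^{i\bar j}\partial_{\bar j}\alpha_i$. The definitions give $\widehat S-S=\operatorname{div}\eta$ and $\partial_{\bar j}(g^{i\bar j}\det g)=g^{i\bar j}\bar\eta_j\det g$. Thus, for real Lipschitz functions $w$ with compact support,
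\begin{equation}\label{parts}
\int w\operatorname{div}\alpha\,dV_g=-\int\langle\alpha,\partial w+w\eta\rangle_g\,dV_g.
\end{equation}

\subsection{Bounded Geometry and K\"ahler--Einstein Metrics}
\begin{defn}
A K\"ahler manifold $(X,h)$ has \emph{bounded geometry} if for each $y\in X$ there is a holomorphic chart $\phi_y:\BB^n\to X$ with $\phi_y(0)=y$, such that the matrix of $\phi_y^*h$, its inverse and each of its derivatives are bounded independently of $y$.
\end{defn}

Such a metric is complete, and every compact K\"ahler manifold has bounded geometry.

\begin{thm}[Cheng--Yau \cite{CY}, Mok--Yau \cite{MY}]\label{KE}
Every bounded pseudoconvex domain $\Omega$ has a unique complete K\"ahler metric $h_\Omega$ with $\Ric(h_\Omega)=-(n+1)h_\Omega$.

(1) If $\Omega=\{\rho<0\}$ is smoothly bounded and the defining function $\rho$ is strictly plurisubharmonic near $\overline\Omega$, then $h_\Omega$ has bounded geometry and is bi-Lipschitz to the metric with potential $-\log(-\rho)$.

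(2) If domains $\Omega_j\Subset\Omega$ as in (1) increase to $\Omega$, then $\det h_{\Omega_j}\to\det h_\Omega$ pointwise.
\end{thm}

\begin{rmk}\label{graham}
For $\Omega$ as in (1), the boundary estimates of the Kobayashi metric \cite{Gr,BaB} give $K_\Omega(z,v)^2\geq c(|\partial\rho(v)|^2/\rho^2+|v|^2/|\rho|)$. Hence $|v|_{h_\Omega}\leq MK_\Omega(z,v)$ for some constant $M$.
\end{rmk}

If $g$ is Hermitian, $\Ric(h)=-(n+1)h$ and $u=\log(\det h/\det g)$, then
\begin{equation}\label{lapu}
\square_gu=(n+1)\tr_gh+S,\qquad \tr_gh\geq ne^{u/n},
\end{equation}
where $S$ is the scalar curvature of $g$. Equality holds in the second relation only if $h=e^{u/n}g$.

\section{Extremal discs and volume elements}\label{sec3}
In the first two subsections, $(X,h)$ is a K\"ahler manifold of bounded geometry such that, for some constant $M$,
\begin{equation}\label{hyp}
\Ric(h)\geq-(n+1)h,\qquad |v|_h\leq MK_X(z,v)\quad\text{on }TX.
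\end{equation}
Norms of tangent vectors refer to $h$ unless indicated otherwise. Every $f\in\operatorname{Hol}(\Delta,X)$ then satisfies
\begin{equation}\label{schwarz}
|f'(\zeta)|\leq\frac{M}{1-|\zeta|^2}.
\end{equation}

\subsection{Deformation of Discs}
We define
\[
A(f):=\frac1\pi\int_\Delta|f'|^2d\lambda,\qquad T(f):=\frac1\pi\int_\Delta|f'|^2\log\frac1{|\zeta|^2}\,d\lambda.
\]
Green's formulas for $\psi\in C^2(\overline\Delta)$ are
\begin{equation}\label{green}
\frac1\pi\int_\Delta\psi_{\zeta\bar\zeta}\,d\lambda=\tfrac12\langle\partial_r\psi\rangle,\qquad
\frac1\pi\int_\Delta\psi_{\zeta\bar\zeta}\log\frac1{|\zeta|^2}\,d\lambda=\langle\psi\rangle-\psi(0).
\end{equation}

Fix $f_*\in\operatorname{Hol}(\Delta,X)$ with $A(f_*)<\infty$. The frames and the second variation formulas below are those of \cite{OAI}. Instead of proving boundary regularity, as is done there, we deform the dilations of $f_*$ and keep track of the constants. For $0<\sigma<1/2$ put
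\[
f(\zeta):=f_*((1-\sigma)\zeta),\qquad\Lambda:=\log(2/\sigma).
\]
Then $f$ is holomorphic near $\overline\Delta$, and $A(f)\leq A(f_*)$, $T(f)\leq T(f_*)$ and $|f'|\leq M/\sigma$ on $\overline\Delta$. The positive constants $c,C$ in this subsection may depend on $(X,h)$, $M$ and $A(f_*)$, but not on $\sigma$.

\begin{lemma}\label{frame}
There is a holomorphic frame $e_1,\dots,e_n$ of $f^*TX$, smooth on $\overline\Delta$ and orthonormal on $\partial\Delta$, whose Gram matrix $G$ satisfies

(1) $\log\det G(0)\geq-(n+1)T(f)$ and $\frac12\langle\partial_r\tr G\rangle\leq(n+1)A(f)$;

(2) $C^{-1}I\leq G\leq CI$ on $\Delta$, and $\sum_k\int_\Delta|\nabla_\zeta e_k|^2d\lambda\leq C$.
\end{lemma}

\begin{proof}
The bundle $f^*TX$ is holomorphically trivial near $\overline\Delta$. A smooth positive definite matrix function on $\partial\Delta$ can be written as $B^*B$, with $B$ holomorphic on $\Delta$ and smooth and invertible on $\overline\Delta$ (apply \cite[Theorem 8.1.1]{PS} to its square root). This gives the frame.

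We have $(\log\det G)_{\zeta\bar\zeta}=-\Ric(h)(f',\bar f')\leq(n+1)|f'|^2$. On $\partial\Delta$ we have $G=I$, so $\log\det G=0$ and $\partial_r\log\det G=\partial_r\tr G$ there. Now (1) follows from \eqref{green}.

Let $s=\sum a^ke_k$ for a constant unit vector $a\in\CC^n$. Since the curvature of $h$ is bounded, $(\log|s|^2)_{\zeta\bar\zeta}\geq-C|f'|^2$. Also $\log|s|^2=0$ on $\partial\Delta$. For an automorphism $\tau$ of $\Delta$, formula \eqref{green} applied to $\log|s\circ\tau|^2$ gives
\[
\log|s(\tau(0))|^2\leq CT(f\circ\tau)\leq C\big(2M^2+A(f)\log4\big).
\]
Here we used \eqref{schwarz} on $|\zeta|<1/2$ and $A(f\circ\tau)=A(f)$ on the rest of $\Delta$. Thus $G\leq CI$, and the same argument for the dual frame gives $G^{-1}\leq CI$. Finally,
\[
(\tr G)_{\zeta\bar\zeta}\geq\sum_k|\nabla_\zeta e_k|^2-C|f'|^2.
\]
Integrating this and using (1), we obtain (2).
\end{proof}

\begin{lemma}\label{deform}
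For each $i\in\{1,\dots,n\}$ there is a holomorphic map $F:\Delta\times\{|t|<\varrho\}\to X$, where $\varrho=c/\Lambda$, such that the discs $F_t=F(\cdot,t)$ have the following properties.

(1) $F_0=f$, $F_t(0)=f(0)$ and $\partial_tF(\zeta,0)=\zeta e_i(\zeta)$.

(2) $A(F_t)$, $T(F_t)$ and $F_t'(0)$ are smooth in $t$ for $|t|<\varrho/4$, and their derivatives of order at most three are bounded there by $C\Lambda^3$.

(3) At $t=0$ we have $\partial_t\partial_{\bar t}T(F_t)=1$ and $\partial_t\partial_{\bar t}A(F_t)=1+\frac12\langle\partial_rG_{ii}\rangle$.
\end{lemma}

\begin{proof}
\emph{Step 1: an exponential map which is holomorphic on the fibres.} By bounded geometry there is a uniformly locally finite partition of unity $\{\chi_\alpha\}$ with uniformly bounded derivatives, each $\chi_\alpha$ being supported in $\{|z_\alpha|<1/2\}$ for one of the coordinate systems $z_\alpha=\phi_{y_\alpha}^{-1}$. For $x'$ within a fixed small distance of $x$, put
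\[
L_x(x'):=\sum_\alpha\chi_\alpha(x)\,(dz_\alpha)_x^{-1}\big(z_\alpha(x')-z_\alpha(x)\big)\in T_xX.
\]
This map is holomorphic in $x'$. At $x'=x$ it vanishes and its differential is the identity. By the Cauchy estimates for the changes of coordinates and the inverse function theorem, it has a holomorphic inverse $E(x,\cdot)$ on $\{|\xi|<c\}\subset T_xX$. In a chart $\phi_y$, for $x$ near the centre, we have $E(x,\xi)=x+\xi+O(|\xi|^2)$, and $(\partial_\xi E)^{-1}$ and the derivatives of $E$ are bounded independently of $y$. In particular $|\partial_{\bar x}E|\leq C|\xi|^2$.

\emph{Step 2: the Cauchy--Riemann equation.} By Lemma \ref{frame}(2), the map
\[
\Psi(\zeta,a):=E\Big(f(\zeta),\sum_ka^ke_k(\zeta)\Big)
\]
is defined for $a\in\CC^n$ with $|a|<c$. It is holomorphic in $a$, and we may assume that $\Psi(\zeta,a)\in\phi_{f(\zeta)}(\frac12\BB^n)$. A map $\zeta\mapsto\Psi(\zeta,a(\zeta))$ is holomorphic exactly when
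\[
\partial_{\bar\zeta}a=b(\zeta,a),\qquad b:=-(\partial_a\Psi)^{-1}\partial_{\bar\zeta}\Psi.
\]
The function $b$ is holomorphic in $a$. Since $f$ and the $e_k$ are holomorphic, $\partial_{\bar\zeta}\Psi=\partial_{\bar x}E\cdot\bar f'$ in a chart. After decreasing $c$ we therefore have
\begin{equation}\label{best}
|b(\zeta,a)|\leq C|f'(\zeta)||a|^2,\qquad|\partial_ab(\zeta,a)|\leq C|f'(\zeta)||a|.
\end{equation}

Let $P\psi(\zeta)=\frac1\pi\int_\Delta\frac{\psi(w)}{\zeta-w}d\lambda(w)$ be the Cauchy transform, and $P_0\psi=P\psi-P\psi(0)$. Using $|f'|\leq M/\sigma$ where $|w-\zeta|<\sigma$ and the Cauchy--Schwarz inequality elsewhere, we get
\begin{equation}\label{cauchy}
\int_\Delta\frac{|f'(w)|}{|\zeta-w|}\,d\lambda(w)\leq2\pi M+\big(\pi A(f)\big)^{1/2}(2\pi\Lambda)^{1/2}\leq C\Lambda.
\end{equation}
Let $\mathbf e_i$ be the $i$-th standard vector of $\CC^n$, let $\varrho=c/\Lambda$ with $c$ small, and let $|t|<\varrho$. By \eqref{best} and \eqref{cauchy}, the map
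\[
a\longmapsto t\zeta\mathbf e_i+P_0\big(b(\cdot,a)\big)
\]
is a $\frac12$-contraction of the closed ball of radius $2\varrho$ in $C(\overline\Delta,\CC^n)$ into itself. Its fixed point $a_t$ is holomorphic in $t$, being the uniform limit of the iterates of $0$. It satisfies
\[
a_t(0)=0,\qquad|a_t|\leq2|t|,\qquad a_t=t\zeta\mathbf e_i+O(\Lambda|t|^2).
\]
The Beurling transform $\partial_\zeta P$ is bounded on $L^2$, so $\|a_t\|_{W^{1,2}(\Delta)}\leq C$.

Put $F(\zeta,t):=\Psi(\zeta,a_t(\zeta))$. This map is continuous, holomorphic in $t$, and holomorphic in $\zeta$ by Weyl's lemma. Hence it is holomorphic, and (1) holds.

\emph{Step 3: estimates.} We have $|\partial_\zeta F|\leq C(|f'|+\sum_k|\nabla_\zeta e_k|+|\partial_\zeta a_t|)$, so $A(F_t)\leq C$ by Lemma \ref{frame}(2). Let $q(\zeta)$ be the mean of $|\partial_\zeta F(\zeta,t)|^2$ over $|t|=\varrho/2$. Then $\int_\Delta q\,d\lambda\leq C$, and $q\leq2M^2$ on $|\zeta|<1/2$ by \eqref{schwarz}. Hence
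\[
\int_\Delta\Big(1+\log\frac1{|\zeta|^2}\Big)q\,d\lambda\leq C.
\]
For fixed $\zeta$, both $F$ and $\partial_\zeta F$, read in the chart $\phi_{f(\zeta)}$, are holomorphic in $t$. By Cauchy's formula, the derivatives of order $k$ of $|\partial_\zeta F|_h^2$ in $(t,\bar t)$ are bounded by $C_k\Lambda^kq(\zeta)$ for $|t|<\varrho/4$. So we may differentiate $A(F_t)$ and $T(F_t)$ under the integral sign, and (2) holds for them. It holds for $F_t'(0)$ because this vector is holomorphic in $t$ and has norm at most $M$.

Since $h$ has local potentials, $\partial_t\partial_{\bar t}|\partial_\zeta F|^2=\partial_\zeta\partial_{\bar\zeta}|\partial_tF|^2$. At $t=0$ the right side is $(|\zeta|^2G_{ii})_{\zeta\bar\zeta}$, and \eqref{green} gives (3).
\end{proof}

\subsection{Comparison of Volume Elements}
For compact $X$ the next result is contained in \cite{Zh}.

\begin{proposition}\label{vol}
Let $(X,h)$ be a K\"ahler manifold of bounded geometry satisfying \eqref{hyp}. If $\beta$ is a positive definite Hermitian form on $T_pX$ with $|v|_\beta\leq K_X(p,v)$ for all $v$, then $\det\beta\leq\det h(p)$.
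\end{proposition}

\begin{proof}
Replacing $\beta$ by $\theta\beta$ and letting $\theta\to1$ at the end, we may assume that $|v|^2_\beta\leq\theta K_X(p,v)^2$ with $\theta<1$. Let
\[
U(v):=-\log(1-|v|_\beta^2).
\]
This function is smooth near the compact set $\{|v|^2_\beta\leq\theta\}$, which contains the derivative at $0$ of every disc centred at $p$. Its complex Hessian $U''(v)$ is positive definite, and
\begin{equation}\label{MA}
\det U''(v)=e^{(n+1)U(v)}\det\beta.
\end{equation}

For $\epsilon>0$ let $m(\epsilon)$ be the infimum of
\[
J_\epsilon(f):=T(f)+\epsilon A(f)-U(f'(0))
\]
over all $f\in\operatorname{Hol}(\Delta,X)$ with $f(0)=p$. Then $\log(1-\theta)\leq m(\epsilon)\leq0$, the upper bound coming from the constant disc. These discs form a compact family by \eqref{schwarz} and the completeness of $h$. By Fatou's lemma the infimum is attained at a disc $f_\epsilon$, which has finite area. The function $m$ is monotone and bounded, and $m(\epsilon/2)\leq m(\epsilon)-\frac\epsilon2A(f_\epsilon)$. Therefore
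\begin{equation}\label{small}
\lim_{\epsilon\to0}\epsilon A(f_\epsilon)=0.
\end{equation}

Fix $\epsilon$ and apply the previous subsection to $f_*=f_\epsilon$. Write $v=f'(0)=(1-\sigma)f_\epsilon'(0)$. Since dilation does not increase $T$ or $A$,
\begin{equation}\label{almost}
J_\epsilon(f)\leq m(\epsilon)+C\sigma,\qquad\text{and hence}\qquad T(f)\leq U(v)+C\sigma.
\end{equation}
For the family of Lemma \ref{deform} with index $i$, put $j_i(t)=J_\epsilon(F_t)$. Then $j_i(t)\geq m(\epsilon)\geq j_i(0)-C\sigma$. For small $\sigma$ we have $\sigma^{1/3}<\varrho/4$. Averaging the Taylor expansion of $j_i$ over $|t|=\sigma^{1/3}$, we find
\[
\partial_t\partial_{\bar t}j_i(0)\geq-C\sigma^{1/3}\Lambda^3.
\]
The vector $F_t'(0)$ is holomorphic in $t$, with derivative $e_i(0)$ at $t=0$. We sum over $i$ and use Lemma \ref{deform}(3) and Lemma \ref{frame}(1) to get
\[
\sum_iU''(v)\big(e_i(0),e_i(0)\big)\leq n+\epsilon\big(n+(n+1)A(f_\epsilon)\big)+C\sigma^{1/3}\Lambda^3.
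\]
The left side is the trace of the matrix of $U''(v)$ in the basis $e_i(0)$. By \eqref{MA}, Lemma \ref{frame}(1) and \eqref{almost}, the determinant of this matrix is
\[
e^{(n+1)U(v)}\det G(0)\,\frac{\det\beta}{\det h(p)}\geq e^{-C\sigma}\frac{\det\beta}{\det h(p)}.
\]
We apply the inequality of arithmetic and geometric means and let $\sigma\to0$. This gives
\[
n\Big(\frac{\det\beta}{\det h(p)}\Big)^{1/n}\leq n+\epsilon\big(n+(n+1)A(f_\epsilon)\big),
\]
and \eqref{small} finishes the proof.
\end{proof}

The conclusion involves neither $M$ nor the constants of bounded geometry, so it is stable under exhaustion.

\begin{cor}\label{voldom}
Let $\Omega\subset\CC^n$ be a bounded pseudoconvex domain and $p\in\Omega$. If $\beta$ is a positive definite Hermitian form with $|v|_\beta\leq K_\Omega(p,v)$ for all $v$, then $\det\beta\leq\det h_\Omega(p)$.
\end{cor}

\begin{proof}
Exhaust $\Omega$ by smoothly bounded strongly pseudoconvex domains $\Omega_j\ni p$. Then $K_{\Omega_j}\geq K_\Omega$. By Theorem \ref{KE}(1) and Remark \ref{graham}, Proposition \ref{vol} applies and gives $\det\beta\leq\det h_{\Omega_j}(p)$. Now use Theorem \ref{KE}(2).
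\end{proof}

\subsection{Scaling Sequence}
This subsection is needed only for statement (5) of Theorem \ref{main}. We first recall Lempert's theorem.

\begin{thm}[\cite{L1,L2}]\label{lempert}
Let $D\subset\CC^n$ be a bounded convex domain, $z\in D$ and $v\neq0$. There are holomorphic maps $f:\Delta\to D$ and $\ell:D\to\Delta$ with $\ell\circ f=\operatorname{id}$, $f(0)=z$ and $f'(0)=v/K_D(z,v)$, such that
\begin{equation}\label{fibre}
d\ell_{f(\zeta)}\big(w-f(\zeta)\big)=0\quad\text{whenever }\ell(w)=\zeta.
\end{equation}
\end{thm}

Lempert constructs these maps on smooth strongly convex domains. All the stated properties pass to bounded convex domains by exhaustion and Montel's theorem.

On strongly pseudoconvex domains, the Kobayashi and Carath\'eodory metrics agree in an open set of directions near the boundary, see \cite{GZ} and the references there. The following is a local substitute.

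\begin{lemma}\label{scale}
Let $\Omega\subset\CC^n$, $n\geq2$, be a bounded domain whose boundary is $C^2$ and strongly pseudoconvex near $p$, and let $V$ be a neighbourhood of $p$. There are a domain $D\subset\Omega\cap V$, biholomorphic to a bounded convex domain, and a nonempty open set $\mathcal O\subset D\times(\CC^n\setminus\{0\})$ on which $K_\Omega=K_D$.
\end{lemma}

\begin{proof}
In suitable holomorphic coordinates $w=(w_1,w')$ centred at $p$, the domain has a defining function $-\operatorname{Re}w_1+L(w)+o(|w|^2)$, where $L$ is a positive definite Hermitian form and $L(0,w')=|w'|^2$. For small $r$, the set $D:=\Omega\cap\{|w|<2r\}$ lies in $V$ and is convex in these coordinates, and $\operatorname{Re}w_1>c|w|^2$ on $D$. Let $d=\operatorname{diam}\Omega$. Fix $\kappa\in(0,1)$ such that, in the original coordinates, $|x-z|\geq\kappa d$ whenever $|w(z)|\leq r/2$ and $r\leq|w(x)|<2r$.

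Let $\alpha_j(w):=(jw_1,\sqrt j\,w')$. The convex domains $D_j:=\alpha_j(D)$ lie in the taut domain $\{\operatorname{Re}w_1>c|w'|^2\}$. They converge to the model domain $\widehat D:=\{\operatorname{Re}w_1>|w'|^2\}\cong\BB^n$, with locally uniform convergence of the rescaled defining functions.

Take any sequence $(z_j,v_j)\to(\mathbf e_1,\mathbf e_2)$, and let $f_j,\ell_j$ be given by Theorem \ref{lempert} for $(D_j,z_j,v_j)$. We claim that, for large $j$,
\begin{equation}\label{far}
|\ell_j|<\kappa\quad\text{on }\alpha_j\big(D\cap\{|w|\geq r\}\big).
\end{equation}
It is enough to prove this along a subsequence for which $f_j\to f:\Delta\to\widehat D$ and $\ell_j\to\ell:\widehat D\to\Delta$. The limits satisfy $\ell\circ f=\operatorname{id}$ and \eqref{fibre}. By the uniqueness of complex geodesics in the ball, $f(\zeta)=\mathbf e_1+\zeta\mathbf e_2$. With respect to the Hermitian metric $K_{\widehat D}$, the functional $d\ell_{f(\zeta)}$ attains its norm in the direction $f'(\zeta)$. Its kernel is therefore the orthogonal complement of $\mathbf e_2$. A computation with the potential $-\log(\operatorname{Re}w_1-|w'|^2)$ gives
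\[
\ker d\ell_{f(\zeta)}=\{\xi:2\xi_2=\zeta\xi_1\}.
\]
This has two consequences. First, \eqref{fibre} gives $\ell(w)=2w_2/(w_1+1)$. Second, $|\partial_{w_1}\ell_j(f_j(\zeta))|$ is bounded below for $|\zeta|=\kappa$ and large $j$, so \eqref{fibre} gives $|w_1|\leq C(1+|w'|)$ on $\{|\ell_j|=\kappa\}$. As $c|w'|^2<|w_1|$ on $D_j$, these level sets lie in a fixed ball $\{|w|\leq R\}$.

The set $D_j\cap\{\operatorname{Re}w_1>R\}$ is connected and misses $\{|\ell_j|=\kappa\}$. For large $j$ it contains $(R+1)\mathbf e_1$, where $\ell_j\to0$, so $|\ell_j|<\kappa$ on this set. It also contains $\alpha_j(D\cap\{|w|\geq r\})$ once $jcr^2>R$. This proves \eqref{far}.

Since the sequence $(z_j,v_j)$ was arbitrary, for some large $j$ the bound \eqref{far} holds for all data in a neighbourhood of $(\mathbf e_1,\mathbf e_2)$. Going back to $D$, we obtain a nonempty open set $\mathcal O$ with the following property. For $(z,v)\in\mathcal O$ we have $|w(z)|<r/2$, and there is $\ell\in\operatorname{Hol}(D,\Delta)$ with $\ell(z)=0$, $|d\ell_z(v)|=K_D(z,v)$ and $|\ell|<\kappa$ on $D\cap\{|w|\geq r\}$. By the choice of $\kappa$, the function
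\[
\psi(x):=\begin{cases}\log\max\{|\ell(x)|,\,|x-z|/d\},&x\in D,\\ \log(|x-z|/d),&x\in\Omega\setminus D,\end{cases}
\]
is negative and plurisubharmonic on $\Omega$. Let $\gamma\in\operatorname{Hol}(\Delta,\Omega)$ with $\gamma(0)=z$. Then $\psi\circ\gamma-\log|\zeta|$ is subharmonic on $\Delta\setminus\{0\}$ and bounded above near $0$, so it is nonpositive by the maximum principle. Letting $\zeta\to0$ gives $|d\ell_z(\gamma'(0))|\leq1$. Hence $K_\Omega(z,v)\geq K_D(z,v)$. The reverse inequality holds because $D\subset\Omega$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{cpt}}\label{sec4}
We begin with the inequality opposite to Corollary \ref{voldom}. It is a version of Yau's Schwarz lemma for volume elements \cite{Y1} in which no bound on the Ricci curvature of $g$ is assumed.

\begin{proposition}\label{upper}
Let $g$ be a complete K\"ahler metric on a bounded domain $\Omega\subset\CC^n$, with $S\geq-n(n+1)$ and $\det g\geq c_0>0$. If $h$ is a K\"ahler metric on $\Omega$ with $\Ric(h)=-(n+1)h$, then $\det h\leq\det g$.
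\end{proposition}

\begin{proof}
Put $N=n(n+1)$, $u=\log(\det h/\det g)$ and $\Phi=\log(\det g/c_0)\geq0$. By the hypothesis and \eqref{lapu},
\[
\square_g\Phi=-S\leq N,\qquad\square_gu\geq N(e^{u/n}-1).
\]
Suppose that $u(p)=2a>0$ at some point $p$. Choose $\epsilon>0$ with $\epsilon\Phi(p)<a$ and $1+\epsilon<e^{a/n}$, and let
\[
\psi:=u-\epsilon\Phi-a,\qquad\psi_+:=\max\{\psi,0\}.
\]
Then $\psi(p)>0$. On $\{\psi>0\}$ we have $u>a$, $\psi<u$ and $\Phi<u/\epsilon$. On this set, therefore,
\[
\square_g\psi\geq N(e^{u/n}-1-\epsilon)\geq ce^{u/n},\qquad dV_g\leq c_0e^{u/\epsilon}d\lambda,
\]
with $c>0$. Fix an integer $k>1+n/\epsilon$. Since $\Omega$ has finite Lebesgue measure,
\[
Q:=\int_\Omega\psi_+^{k+1}e^{-(k-1)u/n}\,dV_g\leq c_0\int_{\{u>0\}}u^{k+1}e^{-\left(\frac{k-1}n-\frac1\epsilon\right)u}\,d\lambda<\infty.
\]

As $g$ is complete, for each $R>0$ there is a Lipschitz function $0\leq\chi\leq1$ with compact support and $|\partial\chi|_g\leq1/R$, equal to $1$ on the $g$-ball of radius $R$ about $p$. Let $d\mu=\psi_+e^{u/n}dV_g$ and $I=\int\chi^{2k}d\mu<\infty$. By \eqref{parts} with $\eta=0$,
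\begin{align*}
cI&\leq\int\chi^{2k}\psi_+\,\square_g\psi\,dV_g\\
&\leq\int\big(2k\chi^{2k-1}\psi_+|\partial\psi_+|_g|\partial\chi|_g-\chi^{2k}|\partial\psi_+|_g^2\big)\,dV_g
\leq\frac{k^2}{R^2}\int\chi^{2k-2}\psi_+^2\,dV_g.
\end{align*}
The last integral equals $\int\chi^{2k-2}\psi_+e^{-u/n}d\mu$, which is at most $I^{1-1/k}Q^{1/k}$ by H\"older's inequality. Hence $I\leq(k^2/(cR^2))^kQ$. Letting $R\to\infty$ gives $\psi_+\equiv0$, which contradicts $\psi(p)>0$.
\end{proof}

The next lemma follows the method of Stanton \cite{St}.

\begin{lemma}\label{forelli}
Let $\Omega\subset\CC^n$ be a bounded taut domain. Suppose that $K_\Omega=|\cdot|_g$ on a nonempty open set $W$, where $g$ is Hermitian and $H(g)\equiv-4$. Then there is a holomorphic map $\varphi:\BB^n\to\Omega$ with $K_\Omega(\varphi(0),d\varphi_0(v))=|v|$ for all $v$.
\end{lemma}

\begin{proof}
Fix $z\in W$ and identify $\BB^n$ with the unit ball of $(T_z\Omega,g)$. For each unit vector $v$ choose an extremal disc $f_v$. By the Cauchy estimates there is $r_0>0$, independent of $v$, with $f_v(r_0\Delta)\subset W$. On $r_0\Delta$ put $y=\log\big((1-|\zeta|^2)^2|f_v'|_g^2\big)$. Then $y\leq0=y(0)$. Where $f_v'\neq0$, equation \eqref{gauss} gives
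\[
y_{\zeta\bar\zeta}=\frac{2(e^y-1)}{(1-|\zeta|^2)^2}+\frac{|(\nabla_\zeta f_v')^\perp|_g^2}{|f_v'|_g^2}\geq\frac{2y}{(1-|\zeta|^2)^2}.
\]
By the strong maximum principle the closed set $\{y=0\}$ is open. So $y\equiv0$ and $(\nabla_\zeta f_v')^\perp\equiv0$, and therefore
\[
\nabla_\zeta f_v'=\frac{2\bar\zeta}{1-|\zeta|^2}f_v'\quad\text{on }r_0\Delta.
\]
It follows that $s\mapsto f_v(e^{i\vartheta}\tanh s)$ is the geodesic of the Chern connection with initial velocity $e^{i\vartheta}v$. If $\exp_z$ is the exponential map of this connection, then
\[
f_v(\zeta)=\exp_z\Big(\frac{\operatorname{artanh}|\zeta|}{|\zeta|}\,\zeta v\Big),\qquad|\zeta|<r_0.
\]
By the identity theorem $f_{e^{i\vartheta}v}(\zeta)=f_v(e^{i\vartheta}\zeta)$ on $\Delta$, so $\varphi(\zeta v):=f_v(\zeta)$ defines a map $\BB^n\to\Omega$. It is $C^\infty$ near $0$, with $d\varphi_0=\operatorname{id}$, and it is holomorphic on each complex line through $0$. By Forelli's theorem \cite{Fo}, such a map is holomorphic on $\BB^n$.
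\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (1). By Remark \ref{basic}, $g_\BB$ descends to a complete K\"ahler metric $g$ with $K_\Omega=|\cdot|_g$, and $\Omega$ is pseudoconvex. By uniqueness $g=h_\Omega$. Thus (3) and (5) hold, and the covering map satisfies (4). Clearly (3) implies (2). Three implications remain.
\medskip

\noindent$(2)\Longrightarrow(1)$: Write $K_\Omega=|\cdot|_g$. By Remark \ref{basic}, $\Omega$ is taut and pseudoconvex. Let $h=h_\Omega$ and $u=\log(\det h/\det g)$. Corollary \ref{voldom}, applied at each point $z$ with $\beta=g(z)$, gives $u\geq0$. On the other hand, $S\geq-n(n+1)$ by Lemma \ref{lower}, and $\det g$ has a positive lower bound because $K_\Omega(z,v)\geq|v|/\operatorname{diam}\Omega$. So Proposition \ref{upper} gives $u\leq0$. Hence $u\equiv0$, and \eqref{lapu} becomes
\[
0=(n+1)(\tr_gh-n)+\Theta,
\]
where both terms are nonnegative. Thus $\Theta\equiv0$, and $H(g)\equiv-4$ by Lemma \ref{lower}. Since $g$ is complete, $\Omega$ is covered by $\BB^n$.
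\medskip

\noindent$(4)\Longrightarrow(1)$: The map $d\varphi_0$ is invertible, and $|v|_\beta:=|d\varphi_0^{-1}(v)|$ equals $K_\Omega(\varphi(0),v)$. Put $h=\varphi^*h_\Omega$ and $u=\log(\det h/\det g_\BB)$. Corollary \ref{voldom} gives $u(0)\geq0$. Off the critical set of $\varphi$, \eqref{lapu} gives
\begin{equation}\label{ball}
\square_{g_\BB}u=(n+1)(\tr_{g_\BB}h-n)\geq n(n+1)(e^{u/n}-1)\geq(n+1)u.
\end{equation}
For $r<1$, the function defined in the same way by $\varphi(r\,\cdot)$ satisfies the same inequality and tends to $-\infty$ at $\partial\BB^n$, so its maximum is nonpositive. Letting $r\to1$ we get $u\leq0$. Now $u(0)=0$, and the strong maximum principle shows that the closed set $\{u=0\}$ is open. So $u\equiv0$, and equality in \eqref{ball} gives $\varphi^*h_\Omega=g_\BB$. A local isometry defined on a complete manifold is a covering map, which proves (1).
\medskip

\noindent$(5)\Longrightarrow(4)$: For $n=1$ statement (1) always holds, so let $n\geq2$. The taut domain $\Omega$ is pseudoconvex. Write $K_\Omega=|\cdot|_g$ on $\Omega\cap V$, and take $D$ and $\mathcal O$ from Lemma \ref{scale}. Let $(z,v)\in\mathcal O$, and let $\ell:D\to\Delta$ be given by Theorem \ref{lempert}. Choose a germ of holomorphic curve $\gamma$ with $\gamma(0)=z$, $\gamma'(0)=v$ and $\nabla_\zeta\gamma'(0)=0$. Since $\mathcal O$ is open, near $\zeta=0$ we have
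\[
|\gamma'|_g^2=K_D(\gamma,\gamma')^2\geq\frac{|(\ell\circ\gamma)'|^2}{(1-|\ell\circ\gamma|^2)^2},
\]
with equality at $0$. We compare the Laplacians of the logarithms at $0$ and use \eqref{gauss}. This gives $-\frac12H(g)(v)|v|_g^2\geq2|v|_g^2$. Together with Lemma \ref{lower}, it shows that $H(g)=-4$ on $\mathcal O$.

Let $W$ be the projection of $\mathcal O$ to $D$. For $z\in W$, the polynomial $R(v,\bar v,v,\bar v)+2|v|_g^4$ vanishes on an open set of vectors, hence identically. So $H(g)\equiv-4$ on $W$, and Lemma \ref{forelli} gives (4).
\end{proof}

For the compact case we use the following solution of Kobayashi's conjecture. An exposition is given in \cite{Iw}.

\begin{thm}[{\cite[Theorem 1.1]{OAI}}]\label{ample}
A compact K\"ahler manifold which contains no nonconstant entire curve has ample canonical bundle.
\end{thm}

A comparison with the K\"ahler--Einstein metric was used by Tang \cite{Ta} for pluriclosed metrics of constant holomorphic sectional curvature. Here we have only a lower curvature bound and no condition on the torsion, which we absorb by a weight.

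\begin{proof}[Proof of Theorem \ref{cpt}]
Only $(3)\Longrightarrow(1)$ needs a proof. Write $K_X=|\cdot|_g$. Since $K_X$ is positive definite, $X$ contains no nonconstant entire curve. By Theorem \ref{ample} and the Aubin--Yau theorem \cite{Au,Y2}, there is a K\"ahler metric $h$ with $\Ric(h)=-(n+1)h$. By compactness it has bounded geometry and satisfies \eqref{hyp}. Proposition \ref{vol} gives $u:=\log(\det h/\det g)\geq0$, and hence $\tr_gh\geq n$.

Let $\alpha=\partial u+\frac12\eta$. By \eqref{lapu} and $\operatorname{div}\eta=\widehat S-S$,
\[
\operatorname{div}\alpha=(n+1)\tr_gh+\tfrac12(S+\widehat S)=(n+1)(\tr_gh-n)+\Theta.
\]
For the weight $w=e^{2u}$ we have $\partial w+w\eta=2w\alpha$. So \eqref{parts} yields
\[
\int_Xe^{2u}\Big((n+1)(\tr_gh-n)+\Theta+2|\alpha|_g^2\Big)\,dV_g=0.
\]
By Lemma \ref{lower}, all three terms are nonnegative, so they vanish. From $\tr_gh=n$ and $u\geq0$ we get $g=h$, so $g$ is K\"ahler. From $\Theta\equiv0$ we get $H(g)\equiv-4$. Therefore $X$ is covered by $\BB^n$.
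\end{proof}

\end{document}
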